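# RANK RIGIDITY FOR GARSIDE GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an irreducible Garside group is infinite cyclic, or has an acylindrically hyperbolic central quotient, or has a central quotient acting properly and vertex-transitively on a thick Euclidean building of type $\widetilde A_n$ with $n\ge2$. In the last case the building is given by the divisibility order itself. In particular, the central quotient is acylindrically hyperbolic whenever the finite lattice of simple elements is directly indecomposable and not modular. The divisibility lattice of an arbitrary Garside group is a direct product of lattices of these three kinds.

*Key words:* Garside groups; rank rigidity; acylindrical hyperbolicity; modular lattices; Euclidean buildings.

&nbsp;

This article establishes a structure theorem for the Garside groups of Dehornoy [13]. Let $M$ be a Garside monoid, $\Delta$ a Garside element, and $G$ the group of fractions. The relation $x^{-1}y\in M$, written $x\le y$, makes $G$ a lattice. Call $M$ *irreducible* if this lattice has no nontrivial direct decomposition whose factors are permuted by left multiplications and preserved by right multiplication by $\Delta$. We prove:

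**Theorem A.** *Let $M$ be an irreducible Garside monoid. Then $\Delta$ has a root $\delta\in M$, a power of which generates $Z(G)$, with the following property. Let $X$ be the graph on $G/\langle\delta\rangle$ whose edges are given by the divisors of $\delta$. Exactly one of the following holds:*

*(i) $G=\langle\delta\rangle$;*

*(ii) $G/Z(G)$ is acylindrically hyperbolic, and one of its elements is strongly contracting in $X$;*

*(iii) the lattice $G$ is modular, the divisors of $\delta$ form a finite projective geometry of dimension $n\ge2$, and $X$ is the $1$-skeleton of a thick Euclidean building of type $\widetilde A_n$, on which $G/Z(G)$ acts properly and vertex-transitively.*

**Theorem B.** *If the lattice of divisors of $\Delta$ is directly indecomposable and not modular, then $G/Z(G)$ is acylindrically hyperbolic.*

The hypothesis of Theorem B concerns one finite lattice, which the methods of [13] compute from a presentation. Without irreducibility, the lattice $G$ is a finite direct product, and a trichotomy of the same kind holds for each factor (Proposition 8.1). There is also a version for weak Garside groups, the vertex groups of Garside groupoids of finite type [4]. It applies in particular to all finite index subgroups of Garside groups.

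**Theorem C.** *Let $G$ be a weak Garside group, and $z\in G$ a central positive power of $\Delta$. Suppose that no finite index subgroup of $G$ has $\mathbb Z^2$ in its centre. Then $G/\langle z\rangle$ is finite, or is acylindrically hyperbolic, or acts properly and cocompactly on a locally finite Euclidean building of type $\widetilde A_n$, $n\ge2$, in which some vertex has a thick link.*

Garside groups were introduced in [14] and [13] to isolate the mechanism behind the normal forms of braids. Picantin [24] decomposed them into crossed products of groups with cyclic centre; see also [17]. The geometry of the pieces has since been understood in two situations.

On the side of negative curvature, Calvez and Wiest attached a hyperbolic graph to every Garside group and asked when it is unbounded [8]. They proved acylindrical hyperbolicity modulo the centre for irreducible spherical Artin groups by constructing explicit elements [9]. They also showed that Morse elements, when they exist, are strongly contracting and loxodromic on that graph [10].

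On the other side, Hirai [21] identified Euclidean buildings of type $\widetilde A$ with certain modular lattices, and Dietzel [15] described the groups whose lattice is assumed to be modular. Haettel and Huang [20] obtained Garside groups from lattices in buildings, including one for which the graph of [8] is bounded. Thus cases (ii) and (iii) were both known to occur. The content of Theorem A is that nothing else does.

The statement is modelled on rank rigidity in nonpositive curvature, proved for manifolds by Ballmann [2] and Burns–Spatzier [7], for $2$-complexes by Ballmann–Brin [3], for cube complexes by Caprace–Sageev [11], and for CAT(0) spaces without $3$-flats by Stadler [26]. These results do not apply here, since a Garside structure does not provide a CAT(0) metric. For Helly groups, which include Garside groups, the question of rank rigidity is recorded in [19, Section 13]. Druţu, Spriano and Zbinden [16] proved a weak form of it, which opposes linear divergence to the existence of a Morse element without describing the groups of the first kind.

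Our method treats the lattice $G$ as if it were the set of integral lattices in a $p$-adic vector space. Filters play the role of vectors and ideals that of linear forms, as in max-plus duality [12]. The use of limit operators and proximal elements is borrowed from linear groups [27], [1], and has a CAT(0) counterpart in [18]. The use of perspectivities is classical in projective geometry, and is close to Leeb's holonomy argument [22]. The main work is to construct perspectivities without assuming modularity, and then to show that they force modularity as soon as a hyperplane contains more than one point.

The article is organized as follows. Section 1 sets up the lattices and reduces to the irreducible case. Section 2 introduces vectors, forms and operators. Section 3 constructs an operator of rank one, and Section 4 constructs projections onto generic hyperplanes. Section 5 shows that these hyperplanes are homogeneous, which leads to a dichotomy. Its two branches are treated in Sections 6 and 7, and the theorems are deduced in Section 8.

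## 1. Garside lattices

The factors of a Garside group need not be groups, so we work with lattices carrying a group action.

**Definition 1.1.** A *Garside lattice* is a nonempty lattice $L$ with finite intervals, together with an automorphism $x\mapsto x+1$, called the *shift*, such that $x<x+1$ for all $x$, and such that any $x,y$ satisfy $y\le x+n$ for some $n\in\mathbb Z$. The least such $n$ is denoted by $d(x,y)$.

We fix a base element $o\in L$. The function $\operatorname{dist}(x,y)=d(x,y)+d(y,x)$ is the path metric of a locally finite graph $X(L)$ on $L/\mathbb Z$. Indeed, when $d(y,x)=0$, the elements $y\wedge(x+t)$ for $0\le t\le d(x,y)$ form a path from $x$ to $y$. For a map $g$ we write $g+n$ for $x\mapsto gx+n$.

**Definition 1.2.** Let a group $\Gamma$ act by automorphisms on a Garside lattice $L$, some central element acting as the shift. The pair $(L,\Gamma)$ is *admissible* if it satisfies:

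- $(C_1)$ $\Gamma$ has finitely many orbits in $L$;
- $(C_2)$ for every finite $F\subseteq\Gamma$ and every $k$, the centralizer of $F$ has finitely many orbits in
$$L(F,k)=\{x\;;\ x-k\le gx\le x+k\text{ for all }g\in F\};$$
- $(C_3)$ every order-preserving map $L\to L$ that commutes with $\Gamma$ is an automorphism.

These conditions are unchanged when $L$ is replaced by the opposite lattice, with shift $x\mapsto x-1$. Every statement below therefore has a *dual*, which we use freely. We write $r$ for the greatest length of a chain in an interval $[x,x+1]$; it is finite by $(C_1)$.

**Lemma 1.3.** *Suppose that $\Gamma$ satisfies $(C_1)$ and has finite stabilizers. Then some invariant subset $L'$ of $L$ is a Garside lattice for the induced order, with $(L',\Gamma)$ admissible.*

*Proof.* Fix $x$. If $\gamma x\in L(F,k)$, the tuple $(\gamma^{-1}g\gamma)_{g\in F}$ belongs to a fixed finite set. If $\gamma$ and $\gamma'$ give the same tuple, then $\gamma'\gamma^{-1}$ centralizes $F$. This proves $(C_2)$ for every invariant subset.

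Among the nonempty invariant subsets that are lattices for the induced order, choose $L'$ with the fewest orbits. Let $f:L'\to L'$ be order-preserving and equivariant. Some power $f'$ of $f$ acts idempotently on the set of orbits. It maps each orbit of $N=f'(L')$ onto itself, and does so bijectively because stabilizers are finite. For $x\in N$, it injects $[x,x+k]\cap N$ into $[f'x,f'x+k]\cap N$, and these sets have the same cardinality. So $f'$ restricts to an order automorphism of $N$. Hence $N$ is an order retract of $L'$, and thus a lattice. By minimality $N=L'$, so $f'$ and $f$ are automorphisms. ∎

A Garside group $G$ is a Garside lattice with $x+1=x\Delta$. Let $\Gamma$ be generated by the left multiplications and the shift. A power of $\Delta$ is central, so $G$ has finite index in $\Gamma$ and stabilizers are finite. There is only one orbit, so Lemma 1.3 shows that $(G,\Gamma)$ itself is admissible.

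**Definition 1.4.** The pair $(L,\Gamma)$ is *reducible* if $L$ is a direct product of at least two Garside lattices, with componentwise shift, whose factors are permuted by $\Gamma$. Otherwise it is *irreducible*.

**Lemma 1.5.** *Every admissible pair has a decomposition $L=L_1\times\dots\times L_m$ into Garside lattices permuted by $\Gamma$, such that each factor $L_i$, with its stabilizer $\Gamma_i$, is admissible and irreducible. If $\Gamma$ is transitive on $L$, then $\Gamma_i$ is transitive on $L_i$.*

*Proof.* A decomposition has at most $r$ factors; take one with $m$ maximal. A decomposition of $(L_i,\Gamma_i)$ could be transported to all translates of $L_i$, so the factors are irreducible.

Condition $(C_1)$ passes to $\Gamma_i$, which has finite index. For $(C_2)$, fix the other coordinates: this embeds $L_i(F,k)$ in some $L(F,k')$. For $(C_3)$, transport an equivariant map of $L_i$ to the translates of $L_i$, and take the identity on the remaining factors. The result is an equivariant map of $L$, hence an automorphism.

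Finally, the number of coordinates of $x\in L$ lying in a given $\Gamma$-orbit of $\bigsqcup_jL_j$ is $\Gamma$-invariant. If $\Gamma$ is transitive it is constant, and varying the $i$-th coordinate shows that $L_i$ lies in one orbit. ∎

**Lemma 1.6.** *If $(L,\Gamma)$ is admissible and irreducible, the group $Q$ of equivariant automorphisms of $L$ is infinite cyclic, generated by a map $q$ with $qx>x$ for all $x$.*

*Proof.* By $(C_3)$, $Q$ is closed under pointwise joins and meets, so it is a lattice-ordered group. By $(C_1)$, its intervals are finite and each element lies below a power of the shift. By Birkhoff's theorem [6, Chapter XIII], a lattice-ordered group whose positive cone has the descending chain condition is a direct sum of copies of $\mathbb Z$, ordered componentwise.

Suppose there are at least two copies. Then the shift is a product $\alpha\beta$ with $\alpha,\beta>\mathrm{id}$ and $\alpha^n\wedge\beta^n=\mathrm{id}$ for $n\ge0$. Let $L_1$ be the ordered set associated with the preorder "$x\le\alpha^ny$ for some $n$", and define $L_2$ likewise from $\beta$. The map $L\to L_1\times L_2$ is an order embedding. It is onto, since for large $n$ the element $\alpha^nx\wedge\beta^ny$ has the image of $x$ in $L_1$ and that of $y$ in $L_2$.

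If $L_1$ were a singleton, we would have $\beta x\le\alpha^nx\wedge\beta^nx=x$ for every $x$ and large $n$, which is false. The same applies to $L_2$. So both are Garside lattices, contradicting irreducibility. Thus $Q\cong\mathbb Z$, and its positive generator is a root of the shift. ∎

Replacing the shift by $q$, and adjoining $q$ to $\Gamma$, preserves admissibility and irreducibility. We call the resulting pair *reduced*. In a reduced pair, every equivariant order-preserving map is a power of the shift.

**In Sections 2 to 7, $(L,\Gamma)$ is a reduced pair.**

## 2. Vectors and forms

We now complete $L$. The model to keep in mind is the set of $\mathbb Z_p$-lattices in $\mathbb Q_p^n$, with shift $p^{-1}$, completed by the compact submodules of smaller rank.

A *vector* is a filter of $L$, that is, a nonempty subset closed upwards and under $\wedge$. The set $V$ of vectors is ordered by reverse inclusion, and $x\in L$ is identified with its principal filter. The filter $L$ is the least vector $\mathbf 0$. The shift extends to $V$, and we put
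$$v+(-\infty)=\mathbf 0,\qquad \langle v\rangle=\{v+k\;;\ k\in\mathbb Z\cup\{-\infty\}\}.$$
Nonempty families have meets, and families bounded above have joins. Since intervals of $L$ are finite, a vector above an element of $L$ belongs to $L$. Two vectors are *commensurable* if each lies below a shift of the other.

A vector $v$ is determined by its truncations $v\vee(o-n)\in L$. We say that $v_i\to v$ if each truncation of $v_i$ is eventually that of $v$. The sets $\{v\;;\ v\le x\}$ are open, and they are compact as inverse limits of finite intervals. Join is continuous, the order is closed, and bounded monotone families converge. The space $(V\setminus\{\mathbf 0\})/\mathbb Z$ is compact and metrizable.

We shall often use the following analogue of Nakayama's lemma:
$$v\le w\vee(v-1)\quad\Longrightarrow\quad v\le w. \tag{2.1}$$
Indeed, iteration gives $v\le w\vee(v-n)$, and $v-n\to\mathbf 0$. In particular $v\vee(x-1)=x$ forces $v=x$, so the elements of $L$ are isolated in $V$.

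For large $n$, truncation embeds any finite subset of $[v,v+k]$ in $[y,y+k]$, where $y=v\vee(o-n)$. Hence the intervals $[v,v+k]$ of $V$ are finite, and chains in $[v,v+1]$ have length at most $r$.

A *form* is a map $\varphi:L\to\mathbb Z\cup\{-\infty\}$ satisfying
$$\varphi(x\vee y)=\max(\varphi(x),\varphi(y)),\qquad\varphi(x+1)=\varphi(x)+1.$$
The constant $-\infty$ is the zero form, also written $\mathbf 0$. Sending $\varphi$ to the ideal $\{\varphi\le0\}$ identifies the set $V^*$ of forms with the set of vectors of the opposite lattice. Order, join and convergence become pointwise, and $x\in L$ corresponds to $d(x,\cdot)$.

Put $\varphi(v)=\inf\{\varphi(x)\;;\ x\ge v\}$. Then $\varphi(v)\le0$ means that the filter meets the ideal, so the pairing is self-dual. It preserves finite joins in each variable. It is jointly continuous, because $\max(\varphi(v),\varphi(x))=\varphi(v\vee x)$. Moreover, $v\le w$ holds if and only if $\varphi(v)\le\varphi(w)$ for all $\varphi$.

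We say that $\varphi$ *kills* $v$ if $\varphi(v)=-\infty$, and we write $\perp$ for the resulting orthogonality. A *subspace* is a set of the form $A^\perp$. Subspaces are closed, and stable under joins, shifts and passage to smaller elements. So, for a subspace $S\subseteq V$ and $x\in L$, there is a largest vector $x_S\in S$ below $x$.

**Definition 2.1.** An *operator* is a continuous map $T:V\to V$ that preserves finite joins and commutes with the shift. For $u\in V$ and $\varphi\in V^*$, the operator $v\mapsto u+\varphi(v)$ is denoted by $u\otimes\varphi$. If nonzero, it is said to have *rank one*.

Elements of $\Gamma$ define operators. If $To\le o+k$, then $Tv\vee(o-n)$ depends only on $v\vee(o-n-k)$. By Ascoli's theorem these operators form a compact set for uniform convergence on compact sets, and composition is continuous. A family of operators is *bounded* if it lies in such a set. Transposition, which sends $T$ to $\varphi\mapsto\varphi T$, identifies the operators of $L$ with those of the opposite lattice. Note that $T(v^{\perp\perp})\subseteq(Tv)^{\perp\perp}$.

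**Lemma 2.2.** *(i) Every vector outside $L$ is killed by a nonzero form.*

*(ii) Chains of subspaces have length at most $r$.*

*(iii) There is a vector $a\ne\mathbf 0$ such that the nonzero vectors below $a$ are commensurable with $a$ and fall into finitely many classes modulo the shift.*

*Proof.* (i) Put $x_n=v\vee(o-n)$. If $v\notin L$, then $d(x_n,o)\to\infty$. Any limit of the forms $d(x_n,\cdot)-d(x_n,o)$ takes the value $0$ at $o$ and kills $v$.

(ii) Given $S_0\subsetneq\dots\subsetneq S_m$, choose $v_i\in S_i$ and $\varphi_i\in S_{i-1}^\perp$ with $\varphi_i(v_i)=0$. Replacing $(v_i,\varphi_i)$ by $(v_i-iN,\varphi_i+iN)$ with $N$ large, we get $\varphi_i(v_j)<0$ for $i\ne j$. Let $v=\bigvee v_j$. The vectors $(v-1)\vee v_1\vee\dots\vee v_i$ form a chain of length $m$ in $[v-1,v]$.

(iii) Let $h(v)$ be the greatest length of a chain in an interval $[w-1,w]$ with $w$ commensurable with $v$. Suppose $v'\le v$ is not commensurable with $v$, and let $w-1=c_0<\dots<c_h=w$ realize $h(v')$. For large $n$ the vectors $c_i\vee(v-n-1)$ are distinct. By (2.1), the last is strictly below $w\vee(v-n)$. Hence $h(v')<h(v)$.

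Choose $a\ne\mathbf 0$ with $h(a)$ minimal; this gives the first assertion. For each $k$, the map $w\mapsto w\vee(a-k)$ is continuous with finite range on $\{w\le a\}$, so it is locally constant. Hence $K=\{w\le a\;;\ w\not\le a-1\}$ is compact. Each $w\in K$ lies above some $a-k$. Nearby elements $w'\in K$ satisfy $w'\vee(a-k-1)=w$, whence $w'=w$ by (2.1). So $K$ is discrete, and therefore finite. ∎

## 3. Points

Let $\overline\Gamma$ be the closure of $\Gamma$ among operators; it is a semigroup. We show that it contains an operator of rank one.

**Lemma 3.1.** *(i) The only invariant subspaces of $V$ are $\{\mathbf 0\}$ and $V$.*

*(ii) If $u\ne\mathbf 0$, every element of $L$ is a finite join of elements of $\Gamma u$.*

*Proof.* (i) Let $S\ne V$ be invariant. The map $\sigma(x)=x\vee(x+1)_S$ is equivariant and order-preserving, so it is a power of the shift. A nonzero form killing $S$ is $\sigma$-invariant, so $\sigma=\mathrm{id}$. Thus every vector of $S$ below $x+1$ is below $x$, for all $x$, and $S=\{\mathbf 0\}$.

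(ii) Let $j(x)$ be the join of the elements of $\Gamma u$ below $x$. A form killing $j(x)$ kills $\Gamma u$, and is zero by (i). So $j(x)\in L$ by Lemma 2.2(i). The map $j$ is equivariant, order-preserving and idempotent, hence the identity. A finite subfamily suffices because $x$ is isolated. ∎

**Proposition 3.2.** *The semigroup $\overline\Gamma$ contains an operator of rank one.*

*Proof.* Let $a$ be as in Lemma 2.2(iii). By $(C_1)$ there are $C$ and $g_n\in\Gamma$ such that $g_no$ lies between $(a\vee(o-n))-C$ and $(a\vee(o-n))+C$. A limit of the $g_n$ sends $o$ to a vector commensurable with $a$. So there are nonzero $T\in\overline\Gamma$ for which the elements of $E=T(V)\setminus\{\mathbf 0\}$ are pairwise commensurable and form finitely many classes modulo the shift.

Choose such a $T$ with the fewest classes. By Lemma 3.1(ii), $TgT\ne\mathbf 0$ for some $g$. Replacing $T$ by $gT$, we may assume $T^2\ne\mathbf 0$.

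For $T'\in\overline\Gamma$, the operator $TT'$ either vanishes on $E$ or maps $E$ into $E$. In the second case it permutes the classes, by minimality, and so induces an automorphism of $E$ commuting with the shift. Let $H$ be the semigroup of automorphisms obtained in this way.

An automorphism preserving each class translates all classes by the same amount, since its powers preserve the order and the classes are commensurable. Hence $H$ is a group, in which the shift generates a central subgroup of finite index. The transfer gives a homomorphism $\lambda$ from $H$ onto some $\frac1k\mathbb Z$, with finite kernel, taking the value $1$ on the shift. Choose $\gamma$ with $\lambda(\gamma)=1/k$, choose $v\in E$, and put
$$u=\bigvee\{hv\;;\ \lambda(h)\le0\}.$$
The finitely many terms with $\lambda(h)>-1$ suffice, so $u\in E$. The vector $hu$ depends only on $\lambda(h)$ and increases with it. Thus $Hu=\{\gamma^ju\}$ is a chain, and $\gamma^ku=u+1$.

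Write $x\in L$ as a finite join of vectors $gu$. Each $Tgu$ lies in $Hu\cup\{\mathbf 0\}$, so $Tx\in Hu$. Now put
$$\sigma(x)=\bigvee\{g\gamma u\;;\ g\in\Gamma,\ gu\le x\}\in[x,x+1].$$
Since $Tg\gamma u=\gamma Tgu$, we have $T\sigma(x)=\gamma Tx$. But $\sigma$ is equivariant and order-preserving, so it is a power of the shift. Therefore $k=1$, and $T$ takes its values in $\langle u\rangle$. ∎

**Definition 3.3.** Let $u\otimes\varphi\in\overline\Gamma$ have rank one. The *points* are the nonzero elements of the closure of $\Gamma u$. The *copoints* are the nonzero elements of the closure of $\varphi\Gamma$. Their sets are denoted by $P$ and $P^*$. A point $c$ and a copoint $\chi$ are *opposite* if $\chi(c)$ is finite.

For any $v\ne\mathbf 0$, some $\varphi(gv)$ is finite, so the closure of $\Gamma v$ contains $u$, and hence $P$. Thus $P/\mathbb Z$ is the unique minimal closed invariant subset of $(V\setminus\{\mathbf 0\})/\mathbb Z$. It follows that the rank one elements of $\overline\Gamma$ are exactly the operators $c\otimes\chi$ with $c\in P$ and $\chi\in P^*$. We also have:
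$$\text{if $\chi\in V^*$ and $\chi(v)$ is finite, some point $c\le v$ satisfies }\chi(c)=\chi(v). \tag{3.1}$$
For $v\in L$ this follows from Lemma 3.1(ii). In general, apply it to the truncations of $v$ and pass to a limit.

**Lemma 3.4.** *(i) The only subspaces with a finite orbit are $\{\mathbf 0\}$ and $V$.*

*(ii) Given finitely many nonzero vectors $v_i$ and nonzero forms $\chi_j$, there is $g\in\Gamma$ such that all $\chi_j(gv_i)$ and $\chi_j(g^{-1}v_i)$ are finite.*

*(iii) For $\chi\ne\mathbf 0$, the set $P\cap\chi^\perp$ is nowhere dense in $P$.*

*Proof.* (i) Otherwise, take a minimal nonzero subspace with a finite orbit $S_1,\dots,S_m$. We have $m\ge2$ by Lemma 3.1, and $S_i\cap S_j=\{\mathbf 0\}$ for $i\ne j$. The union of the $S_i$ is closed and invariant, so it contains $P$. Hence $x=\bigvee_ix_{S_i}$ for $x\in L$.

Let $c\in P$ and $\chi\in P^*$. Then $c\otimes\chi$ is a limit of elements of $\Gamma$ inducing one permutation $\tau$ of the $S_i$. If $\chi$ does not kill $S_i$, then $c\in S_{\tau(i)}$. So each copoint kills all the $S_i$ but one.

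Given $x_1,\dots,x_m\in L$, put $y=\bigvee_i(x_i)_{S_i}\in L$. Testing against copoints gives $y_{S_i}=(x_i)_{S_i}$. Thus $x\mapsto(x_{S_i})_i$ identifies $L$ with a product of $m$ Garside lattices permuted by $\Gamma$, a contradiction.

(ii) Regard $w=((v_i),(\chi_j))$ as an element of a product $W$ of copies of $V$ and $V^*$, and call a product of subspaces a *box*. By Lemma 2.2(ii), finite unions of boxes are the closed sets of a noetherian topology on $W$. A box is irreducible: given finitely many proper subboxes, choose an element outside each, and take the join.

The closure of $\Gamma w$ therefore has finitely many components, which are boxes permuted by $\Gamma$. By (i) and its dual, a component containing $w$ is all of $W$. So $\Gamma w$ is not contained in a finite union of proper boxes, which proves (ii).

(iii) Otherwise, by minimality and compactness, finitely many translates of $\chi^\perp$ would cover $P$. This contradicts (ii). ∎

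If $L/\mathbb Z$ is finite, then $V=L\cup\{\mathbf 0\}$. The operator of Proposition 3.2 is then injective on $L$, so $L\cong\mathbb Z$.

**Until the end of Section 7, we assume that $L/\mathbb Z$ is infinite.** By compactness some nonzero vector lies outside $L$. By Lemma 2.2(i), (3.1) and its dual, there is a *flag*, meaning a pair $(b,\psi)\in P\times P^*$ such that $\psi$ kills $b$. By minimality, no point lies in $L$.

## 4. Projections

Our next aim is to project $V$ from a generic point onto the hyperplane $\varphi^\perp$ of a generic copoint. This is where $(C_2)$ is used.

**Definition 4.1.** A nonzero vector or form $v$ is *thin* if $v^{\perp\perp}=\langle v\rangle$. A *projection* for an opposite pair $(u,\varphi)$ is an operator $\pi$ such that
$$\pi u=\mathbf 0,\qquad\varphi\pi=\mathbf 0,\qquad \pi v=v\ \ (v\in\varphi^\perp),\qquad\chi\pi=\chi\ \ (\chi\in u^\perp).$$

Thin vectors are points, by (3.1). For a projection $\pi$ and any operator $T$,
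$$Tu=\mathbf 0\ \Rightarrow\ T\pi=T,\qquad\qquad\varphi T=\mathbf 0\ \Rightarrow\ \pi T=T. \tag{4.1}$$
So a projection is unique when it exists, and we denote it by $\pi_u^\varphi$. Its kernel is $u^{\perp\perp}$.

Call a pair $(u,\varphi)\in P\times P^*$ *proximal* if $g^m\to u\otimes\varphi$ for some $g\in\Gamma$. In that case $\varphi(u)=0$, $gu=u$ and $\varphi g=\varphi$.

**Lemma 4.2.** *(i) Let $x-1<y\le x$ in $L$, and put $B=\{v\;;\ v\vee(x-1)=y\}$. Suppose that $g\in\Gamma$ maps $B$ into $B$, and that every $v\le x$ satisfies $gv\in B$ or $gv\le x-1$. Then $g^m\to u\otimes\varphi$, with $u\in B$ and $\varphi(x)=0$.*

*(ii) Let $(u,\varphi)\in P\times P^*$ satisfy $\varphi(u)=0$. If $g\in\Gamma$ is close enough to $u\otimes\varphi$, then $g^m\to u'\otimes\varphi'$, with $(u',\varphi')$ as close to $(u,\varphi)$ as desired.*

*Proof.* (i) Since $gx\ge gy\in B$, we have $gx\in B$. So $(g^m)$ is bounded. Let $v,w\in B$ satisfy $v\vee(x-j)=w\vee(x-j)$, with $j\ge1$. Using $gx\le gv\vee(x-1)$, we get
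$$gw\le gv\vee(gx-j)\le gv\vee(x-j-1),$$
and symmetrically. Hence the compact sets $g^mB$ shrink to a single vector $u$.

For any vector $v$, either some $g^mv$ lies in a shift of $B$, or $d(x,g^mv)$ drops at every step and $g^mv\to\mathbf 0$. So $g^m$ converges to an operator with values in $\langle u\rangle$, which sends $x$ to $u$.

(ii) Choose $x\in L$ with $x\ge u$ and $\varphi(x)=0$, and fix $k\ge1$. For $g$ close to $T=u\otimes\varphi$, we have $gv\vee(x-k)=Tv\vee(x-k)$ for all $v\le x$. Then (i) applies with $y=u\vee(x-1)$. Since $T^2=T$, the same equality holds for all positive powers of $g$, and hence for their limit. Now take $k$ large. ∎

We record an observation that will be used twice. Let $h\in\Gamma$, $x\in L$ and $n\ge1$ satisfy
$$hu=u+n,\qquad\varphi h=\varphi+n,\qquad hx=x\vee(u+n). \tag{4.2}$$
By induction $x=h^{-m}x\vee u$ for $m\ge1$. So $h^{-m}x$ decreases to a vector $a$ with
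$$ha=a,\qquad a\in\varphi^\perp,\qquad x=a\vee u. \tag{4.3}$$

**Proposition 4.3.** *If $(u,\varphi)$ is proximal, then $\pi_u^\varphi$ exists and is a limit of elements of $\Gamma$ preserving $\langle u\rangle$. Moreover $u$ is thin.*

*Proof.* Let $g^m\to u\otimes\varphi$. An element commuting with $g$ commutes with $u\otimes\varphi$, so it shifts $u$ and $\varphi$ by the same integer.

The elements $x_t=o\vee(u+t)$ all lie in one set $L(\{g\},k)$, and $\varphi(x_t)=t$ for large $t$. By $(C_2)$, some $h$ commuting with $g$ satisfies $hx_s=x_{s+n}$, with $s$ large and $n\ge1$. Replace $(u,\varphi)$ by $(u+s,\varphi-s)$, and put $x=x_s$. Then (4.2) holds; let $a$ be as in (4.3).

We claim that every vector of $\varphi^\perp$ lies below a shift of $a$. For $y\in L$, the vector $y^-=\bigwedge_{m\ge0}h^{-m}y$ is commensurable with $a$. Hence the integer
$$d\big(y^-\vee(u+\varphi(y)),\,y\big)$$
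is defined. It is invariant under the centralizer of $\{g,h\}$, so by $(C_2)$ it is bounded on each $L(\{g,h\},k)$.

Let $y_R$ be the largest element of $L$ with $y_R\le x$ and $\varphi(y_R)\le-R$. Since $g$ and $h$ shift $\varphi$ by constants, all the $y_R$ lie in one set $L(\{g,h\},k)$. Also $y_R^-\le a$. Thus
$$y_R\le(a\vee(u-R))+C,$$
with $C$ independent of $R$. A vector $v\le x$ in $\varphi^\perp$ lies below every $y_R$, so $v\le a+C$. This proves the claim.

The sequence $h^{-m!}$ is bounded; let $\pi$ be a limit point. Then $\pi u=\mathbf 0$ and $\varphi\pi=\mathbf 0$. Since $h$ permutes each finite interval $[a-j,a+j]$, the operator $\pi$ fixes every vector commensurable with $a$. By the claim, it fixes $v\vee(a-j)$ for $v\in\varphi^\perp$, and in the limit it fixes $v$.

Next, the forms $d(h^mx,\cdot)$ decrease to an $h$-invariant form $\beta$. If $\chi\in u^\perp$, then $\chi(h^mx)=\chi(x)$ for $m\ge0$, so $\chi\le\beta+\chi(x)$. The same finite interval argument gives $\chi\pi=\chi$. Thus $\pi$ is the projection.

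Finally, $u^{\perp\perp}=\ker\pi$ meets $\varphi^\perp$ only in $\mathbf 0$. So $K=\{v\in u^{\perp\perp}\;;\ \varphi(v)=0\}$ is compact. We have $gK=K$, while $g^m$ converges to the constant $u$ uniformly on $K$. Hence $K=\{u\}$. ∎

To pass from proximal pairs to generic ones, we need a continuity property. For $x,y\in L$, write $y\preceq_ux$ if $y\le x\vee(u+t)$ for some $t$. This is equivalent to
$$\chi(y)\le\chi(x)\quad\text{for all }\chi\in u^\perp,$$
as one sees by taking $\chi=\inf_td(x\vee(u+t),\cdot)$. The dual relation, for a copoint $\varphi$, is $x_{\varphi^\perp}\le y$.

**Definition 4.4.** A point $u$ is *stable* if, for all $x,y\in L$, the truth value of $y\preceq_{u'}x$ is constant for $u'\in P$ near $u$. Stable copoints are defined dually.

For fixed $x,y$ the relation is open in $u$, and $L$ is countable. By Baire's theorem, the stable points form a residual subset of $P$. If $\varphi$ is stable and $\varphi_n\to\varphi$ in $P^*$, then $x_{\varphi_n^\perp}\to x_{\varphi^\perp}$ for every $x\in L$.

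**Proposition 4.5.** *The thin points form a residual subset of $P$.*

*Proof.* We first construct a proximal point with a stability property. For $u\in P$ put $x_t=o\vee(u+t)$. For $s<t$ consider the condition

$(*_{s,t})$ every $v\le x_t-(t-s)$ satisfies $v\vee(x_s-1)\in\{x_s-1,\ x_{s+1}-1\}$.

It is open in $u$. The elements $x_t-(t-s)$ decrease to $u+s$, so the condition persists when $t$ increases. If $u$ is thin, compactness shows that it holds for large $t$. Proximal points are thin and dense, so we may choose a stable $u$ such that, for every $s$, condition $(*_{s,t})$ holds for large $t$.

The pairs $(x_{t-1},x_t)$ lie in finitely many $\Gamma$-orbits. So we can choose $s$ with $x_s<x_{s+1}$, then $t=s+n>s$ and $h\in\Gamma$, such that:

- $h(x_{s-1},x_s)=(x_{t-1},x_t)$;
- $(*_{s,t})$ holds;
- the restriction of $\preceq_c$ to $[x_s,x_s+1]$ is the same for all $c$ in the open set $U=\{c\in P\;;\ o\vee(c+t)=x_t\}$.

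We apply Lemma 4.2(i) to $g=h-n$, $x=x_s$ and $y=x_{s+1}-1$. Its second hypothesis is $(*_{s,t})$. For the first, let $v\in B$. Then $v\vee x_{s-1}=x_s$, so $hv\vee x_{t-1}=x_t$. By (2.1) applied to $u+t$, this gives
$$o\vee hv=x_t. \tag{4.4}$$
Subtracting $n$ and joining with $x-1$, we get $gv\in B$.

So $g^m\to u'\otimes\varphi'$ with $u'\in B$. Taking $v=u'$ in (4.4) gives $u'-s\in U$ and $hx=x\vee(u'+n)$. Thus $\preceq_c$ is constant on $[x,x+1]$ for $c$ near $u'$. Moreover, by (4.3), the projection $\pi=\pi_{u'}^{\varphi'}$ satisfies $\pi x\le x$.

Let $K$ be the set of limits of sequences $v_i\in c_i^{\perp\perp}$, where $c_i\to u'$ in $P$. We claim that $K\subseteq\langle u'\rangle$. The set $K$ is closed and invariant under the stabilizer of $\langle u'\rangle$, hence under $\pi$. Since $\ker\pi=\langle u'\rangle$, if the claim fails then $K$ contains some $w=\pi w\ne\mathbf 0$. Shift $w$ so that $w\le x+1$ and $w\not\le x$, and write $w=\lim v_i$. For large $i$,
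$$w\vee x=v_i\vee x\preceq_{c_i}x.$$
Hence $w\vee x\preceq_{u'}x$, which gives $w=\pi w\le\pi x\le x$. This contradiction proves the claim.

The claim holds equally for every translate of $u'$. So, for each $\varepsilon>0$, the set of points $c$ for which $(c^{\perp\perp}\setminus\{\mathbf 0\})/\mathbb Z$ has diameter less than $\varepsilon$ is a neighbourhood of the dense set $\Gamma u'$. The intersection of these sets consists of thin points. ∎

If $\varphi$ is thin, a form killing $o_{\varphi^\perp}$ kills $\varphi^\perp$, and so belongs to $\langle\varphi\rangle$. By Lemma 2.2(i),
$$o_{\varphi^\perp}\vee c\in L\qquad\text{whenever $\varphi$ is thin and $\varphi(c)$ is finite.} \tag{4.5}$$

**Proposition 4.6.** *If $u$ and $\varphi$ are opposite, stable and thin, then $\pi_u^\varphi$ exists.*

*Proof.* We may assume $\varphi(u)=0$. Take proximal pairs $(u_n,\varphi_n)\to(u,\varphi)$, with projections $\pi_n$. The vectors $a_n=o_{\varphi_n^\perp}$ tend to $a=o_{\varphi^\perp}$. By (4.5), $a_n\vee u_n=a\vee u$ for large $n$. Hence $\pi_n(a\vee u)=a_n$, and $(\pi_n)$ is bounded. Pass to a subsequence with limit $\pi$.

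We have $\pi u=\mathbf 0$ and $\varphi\pi=\mathbf 0$. By stability of $\varphi$, the operator $\pi$ fixes the vectors $x_{\varphi^\perp}$, and these are dense in $\varphi^\perp$.

For $x\in L$, the vector $x'=\pi x\vee u$ lies in $L$, so it equals $\pi_nx\vee u_n$ for large $n$. Thus $x\preceq_{u_n}x'\preceq_{u_n}x$, and by stability the same holds for $u$. For $\chi\in u^\perp$ we obtain $\chi(x)=\chi(x')=\chi(\pi x)$. ∎

**Lemma 4.7.** *There is a flag $(b_0,\psi_0)$ whose two members are stable and thin.*

*Proof.* Let $F\subseteq P/\mathbb Z\times P^*/\mathbb Z$ be a minimal nonempty closed invariant set of flags. It projects onto both factors. Finitely many translates of any compact neighbourhood in $F$ cover $F$, so the two images of that neighbourhood have nonempty interior. Hence preimages of dense open sets are dense in $F$, and Baire's theorem applies. ∎

We fix such a flag. The translates of $b_0$ and of $\psi_0$ under $\Gamma$ are called *generic*. They are dense in $P$ and $P^*$, and every generic opposite pair has a projection.

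Let $\varphi$ be generic and let $c$ be any point opposite to it. Put $a=o_{\varphi^\perp}$. For generic $c'$ near $c$, (4.5) gives $\pi_{c'}^\varphi(a\vee c)=a$. Consequently:
$$\text{the operators $\pi_{c'}^\varphi$, for generic $c'$ near $c$, form a bounded family.} \tag{4.6}$$

## 5. Homogeneity of hyperplanes

We now show that all points of a generic hyperplane look alike. The reason is a symmetry: projecting $c$ from $b$ gives the same point as projecting $b$ from $c$.

**Lemma 5.1.** *Let $b,c$ be generic points opposite to a generic $\varphi$. Then $\pi_b^\varphi c$ and $\pi_c^\varphi b$ are killed by the same forms.*

*Proof.* Omit the superscripts. If $\chi$ kills $\pi_cb$, then $\chi\pi_c$ kills $b$. Hence $\chi\pi_c=\chi\pi_c\pi_b=\chi\pi_b$, by (4.1). Evaluating at $c$ shows that $\chi$ kills $\pi_bc$. ∎

An operator $\theta$ is an *equivalence* from a subspace $S$ to a subspace $S'$ if, together with some operator $\theta'$, it induces mutually inverse bijections between them. Equivalences preserve the relation $w\in v^{\perp\perp}$, and hence thinness.

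**Proposition 5.2.** *(i) If $(b,\varphi)$ is a generic opposite pair, then $\pi_b^\varphi$ maps $P$ into $P\cup\{\mathbf 0\}$.*

*(ii) If $\chi$ is generic and $c\in P\cap\chi^\perp$, some equivalence from $\psi_0^\perp$ to $\chi^\perp$ sends $b_0$ to $c$. In particular $c$ is thin.*

*Proof.* Let $(b,\psi)$ be a translate of $(b_0,\psi_0)$, let $\varphi$ be generic and opposite to $b$, and let $c$ be any point opposite to both $\varphi$ and $\psi$. We claim that some equivalence from $\psi^\perp$ to $\varphi^\perp$ sends $b$ to $\pi_b^\varphi c$.

Take generic $c_n\to c$. By (4.1), $\pi_{c_n}^\varphi$ and $\pi_{c_n}^\psi$ are inverse equivalences between $\psi^\perp$ and $\varphi^\perp$. By (4.6) we may assume that both converge, so $\theta=\lim\pi_{c_n}^\varphi$ is an equivalence. The vector $\pi_{c_n}^\varphi b$ is thin, so Lemma 5.1 gives
$$\pi_b^\varphi c_n=\pi_{c_n}^\varphi b+k_n,\qquad k_n\in\mathbb Z.$$
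The limit $\theta b$ is nonzero. So is the limit $\pi_b^\varphi c$, because $\psi(\pi_b^\varphi c)=\psi(c)$. Hence $k_n$ is eventually a constant $k$, and $\theta+k$ proves the claim.

(i) By the claim, $\pi_b^\varphi c$ is thin, and thus a point, whenever $c$ is opposite to $\varphi$ and $\psi$. Such $c$ are dense by Lemma 3.4(iii), and $P\cup\{\mathbf 0\}$ is closed.

(ii) By Lemma 3.4(ii), choose the translate $(b,\psi)$ so that $\chi(b)$ and $\psi(c)$ are finite. Then choose a generic $\varphi$ opposite to $b$ and $c$. Follow the equivalence of the claim by the equivalence $\pi_b^\chi$ from $\varphi^\perp$ to $\chi^\perp$. The image of $b$ is $\pi_b^\chi\pi_b^\varphi c=\pi_b^\chi c=c$. ∎

Thus a generic projection sends every point to a thin vector or to $\mathbf 0$. Dually, its transpose sends every copoint to a thin form or to $\mathbf 0$.

**Definition 5.3.** The pair $(L,\Gamma)$ has *rank one* if $\psi_0^\perp=\langle b_0\rangle$, and *higher rank* otherwise.

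The first case occurs exactly when the generic projections are operators of rank one. So the dichotomy is self-dual, and in the first case we also have $b_0^\perp=\langle\psi_0\rangle$.

## 6. Rank one

Recall that an isometry $f$ of a graph is *strongly contracting* if it has a quasi-isometrically embedded orbit $O=\{f^mo\}$ with the following property: whenever $\operatorname{dist}(x,y)\le\operatorname{dist}(x,O)$, the nearest points to $x$ and to $y$ in $O$ are at uniformly bounded distance.

**Proposition 6.1.** *If $(L,\Gamma)$ has rank one, some $f\in\Gamma$ is strongly contracting in $X(L)$. The subgroup generated by $f$ and the shift has infinite index in $\Gamma$.*

*Proof.* Write $b,\psi$ for $b_0,\psi_0$. As in Proposition 3.2, take $g_n\to T$ with $To$ commensurable with $b$. Since $b$ is thin, $T=b\otimes\alpha$ for some $\alpha\ne\mathbf 0$.

The integers $m_n=d(g_no,o)$ tend to infinity, and we may assume that $g_n^{-1}-m_n\to T'\ne\mathbf 0$. Then $T'T=\mathbf 0$, so $T'b=\mathbf 0$. Since $b^\perp=\langle\psi\rangle$, we get $T'=w\otimes\psi$ for some $w\ne\mathbf 0$.

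By Lemma 3.4(ii), choose $h,k\in\Gamma$ with $\alpha(h^{\pm1}w)$ and $\psi(k^{\pm1}b)$ finite, and put $f_n=kg_nhg_n^{-1}$. Up to shifts,
$$f_n\to kb\otimes\psi,\qquad f_n^{-1}\to b\otimes\psi k^{-1}.$$
By Lemma 4.2(ii), for $f=f_n$ with $n$ large, there are integers $\lambda_\pm$ such that
$$f^{\pm m}-m\lambda_\pm\ \longrightarrow\ u_\pm\otimes\varphi_\pm\qquad(m\to+\infty). \tag{6.1}$$
Modulo shifts, $u_+,u_-,\varphi_+,\varphi_-$ are close to $kb,\ b,\ \psi,\ \psi k^{-1}$ respectively.

No nonzero vector is killed by both $\psi$ and $\psi k^{-1}$, and no nonzero form kills both $b$ and $kb$. By compactness these conditions are open, so they hold for $\varphi_\pm$ and $u_\pm$. The set $\{v\in\varphi_+^\perp\;;\ \varphi_-(v)=0\}$ is then compact and invariant under $f^{-1}-\lambda_-$. By (6.1) it is contained in $\{u_-\}$. Symmetrically and dually,
$$\varphi_\pm^\perp\subseteq\langle u_\mp\rangle,\qquad u_\pm^\perp\subseteq\langle\varphi_\mp\rangle. \tag{6.2}$$

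Put $\lambda=\lambda_++\lambda_-$. By (6.1), $\operatorname{dist}(o,f^mo)=|m|\lambda+O(1)$. This is unbounded because $u_+\notin L$, so $\lambda>0$ and the orbit is quasi-isometrically embedded.

Let $N$ be the set of $y\in L$ for which $o$ is a nearest point of the orbit. Put
$$\bar y=y-d(o,y),\qquad\chi_y=d(y,\cdot)-d(y,o),$$
and let $K$ be the compact closure of $\{(\bar y,\chi_y)\;;\ y\in N\}$. Since $\operatorname{dist}(y,x)-\operatorname{dist}(y,o)=\chi_y(x)+d(x,\bar y)$, every $(v,\chi)\in K$ satisfies
$$\chi(f^mo)+d(f^mo,v)\ge0\qquad(m\in\mathbb Z). \tag{6.3}$$
Also $\chi_y(\bar y)=-\operatorname{dist}(o,y)$. So $\chi$ kills $v$ unless $(v,\chi)$ comes from an element of $N$.

Suppose $v\in\langle u_+\rangle$ or $\chi\in\langle\varphi_-\rangle$. Then $\chi$ kills $v$, and by (6.2) both memberships hold. The left side of (6.3) is then $-m\lambda$, which is impossible for $m>0$. Likewise $v\notin\langle u_-\rangle$ and $\chi\notin\langle\varphi_+\rangle$. By (6.2), the functions $\varphi_\pm(v)$ and $\chi(u_\pm)$ are finite on $K$, and therefore bounded.

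For $x,y\in N$ we have
$$\operatorname{dist}(x,f^my)=\operatorname{dist}(x,o)+\operatorname{dist}(o,y)+\chi_x(f^m\bar y)+\chi_y(f^{-m}\bar x).$$
Convergence in (6.1) is uniform on compact sets. So there are $C$ and $m_0$, independent of $x$ and $y$, such that
$$\operatorname{dist}(x,f^my)\ge\operatorname{dist}(x,o)+\operatorname{dist}(o,y)+m\lambda-C\qquad(m\ge m_0).$$
Thus two vertices whose nearest orbit points are far apart are farther from each other than either is from the orbit. This is strong contraction.

Finally, $f$ and the shift preserve the proper subspace $\langle u_+\rangle$. The last assertion follows from Lemma 3.4(i). ∎

## 7. Higher rank

In this section $(L,\Gamma)$ has higher rank. We first extend the properties of generic points to all points, and then prove that $L$ is modular.

Let $\varphi$ be generic and let $c$ be a point opposite to it. A *limit projection* from $c$ to $\varphi^\perp$ is a limit of operators $\pi_{c_n}^\varphi$, with $c_n$ generic and $c_n\to c$. By (4.6), limit projections exist and are bounded locally uniformly in $c$. Each sends $c$ to $\mathbf 0$, is the identity on $\varphi^\perp$, and maps $P$ into $(P\cup\{\mathbf 0\})\cap\varphi^\perp$.

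**Lemma 7.1.** *For all $\chi,\chi'\in P^*$, there are a generic $\varphi$ and an operator $p$ mapping $P$ into $(P\cup\{\mathbf 0\})\cap\varphi^\perp$, such that $\chi p=\chi$ and $\chi'p=\chi'$.*

*Proof.* First let $\chi,\chi'$ be generic, and let $\pi$ be a generic projection onto $\chi^\perp$.

We show that $\chi$ and $\chi'$ kill a common point. Otherwise, by (3.1), the form $\chi'\pi$ has kernel $\ker\pi$, and it is thin by the dual of Proposition 5.2. Every form $\alpha\pi$ kills $\ker\pi$, so it belongs to $\langle\chi'\pi\rangle$. A vector of $\chi^\perp$ is then determined by its value under $\chi'$. This means that the pair has rank one, a contradiction.

Let $c$ be such a point, let $\varphi$ be any generic copoint opposite to $c$, and let $p$ be a limit projection from $c$ to $\varphi^\perp$. We show that $\chi p=\chi$; the proof for $\chi'$ is the same.

The form $\varphi\pi$ is finite at $c$, so it is thin. If it kills $v$, then $\pi v\in\varphi^\perp\cap\chi^\perp$, so $\chi p\pi$ kills $v$. Hence $\chi p\pi\in\langle\varphi\pi\rangle$. Since $\chi p\pi$ kills $c$, it is zero. Thus $\chi p$ kills $\chi^\perp$, and $\chi p\in\langle\chi\rangle$. Now $\chi p$ and $\chi$ agree on $\varphi^\perp$. The form $\chi$ does not kill $\varphi^\perp$, because $\varphi$ is thin and $\chi\notin\langle\varphi\rangle$. Therefore $\chi p=\chi$.

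In general, approximate $\chi,\chi'$ by generic $\chi_n,\chi'_n$, killing a common point $c_n$. After shifting and extracting, $c_n\to c\in P$. Choose a generic $\varphi$ opposite to $c$, and take for $p$ a limit point of limit projections from $c_n$ to $\varphi^\perp$. ∎

**Lemma 7.2.** *Let $b,c\in P\cup\{\mathbf 0\}$ and $w\in(b\vee c)^{\perp\perp}$. There is $k\in\mathbb Z\cup\{-\infty\}$ such that $\chi(w)=\chi(c)+k$ for all $\chi\in b^\perp$. In particular, every point is thin.*

*Proof.* Suppose first that $b$ and $c$ lie in a generic hyperplane. If $b=\mathbf 0$, the assertion holds because $c$ is thin or zero. Otherwise Proposition 5.2(ii) allows us to assume $b=b_0$. Let $\pi$ be a generic projection from $b_0$. Then $\pi w\in(\pi c)^{\perp\perp}=\langle\pi c\rangle$, and $\chi=\chi\pi$ for $\chi\in b^\perp$. This gives $k$.

In general, let $\chi,\chi'$ be copoints killing $b$, and take $p$ from Lemma 7.1. The first case, applied to $pb$, $pc$ and $pw$, gives a value of $k$ valid for both $\chi$ and $\chi'$. A copoint finite at $c$ determines $k$, and a copoint killing $c$ imposes no condition on it. So one value works for all copoints in $b^\perp$. By the dual of (3.1), it works for all of $b^\perp$. The last assertion is the case $b=\mathbf 0$. ∎

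**Lemma 7.3.** *Let $\varphi$ be generic. For every point $c$ opposite to $\varphi$, the projection $\pi_c^\varphi$ exists and depends continuously on $c$. It preserves $P\cup\{\mathbf 0\}$, and its transpose preserves $P^*\cup\{\mathbf 0\}$.*

*Proof.* Let $p=\lim\pi_{c_n}^\varphi$ be a limit projection from $c$. Let $b$ be a generic point opposite to $\varphi$ with $pb\ne\mathbf 0$. Then $c\notin\langle b\rangle$, so $\pi_b^\varphi c\ne\mathbf 0$. By Lemma 5.1, $\pi_{c_n}^\varphi b$ is a shift of $\pi_b^\varphi c_n$. In the limit, $pb$ is a shift of $\pi_b^\varphi c$, and so it lies in $(b\vee c)^{\perp\perp}$.

By Lemma 7.2, $\chi(pb)=\chi(b)+k$ for all $\chi\in c^\perp$. Taking $\chi=d(o,p\,\cdot)$ and using $p^2=p$, we get $k=0$. These points $b$ are dense by Lemma 3.4(iii). So $\chi p=\chi$ on $P$, and hence on $L$.

Thus every limit projection from $c$ is the projection $\pi_c^\varphi$. Uniqueness and local boundedness give continuity. The last assertion follows from Proposition 5.2(i) and its dual by passing to the limit. ∎

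For points $b,c$ with $\langle b\rangle\ne\langle c\rangle$, the *line* through them is the subspace $\ell(b,c)=(b\vee c)^{\perp\perp}$. Lines have the two expected properties.

*A line is the line through any two of its points that are distinct modulo the shift.* Indeed, let $e\in\ell(b,c)$ be a point outside $\langle b\rangle$. The constant $k$ of Lemma 7.2 is then finite, so $\ell(b,e)=\ell(b,c)$.

*Every copoint $\chi$ kills a point of every line $\ell(b,c)$.* If $\chi$ is generic, take $b$ if $\chi$ kills it, and $\pi_b^\chi c$ otherwise. The general case follows by compactness.

Now fix a generic $\varphi$, and regard $\varphi^\perp$ as the hyperplane at infinity. Put
$$\mathbb A=\{b\in P\;;\ \varphi(b)=0\},\qquad\pi_b=\pi_b^\varphi,\qquad\overrightarrow{bc}=\pi_bc.$$
A line $\ell$ meeting $\mathbb A$ has, modulo the shift, a unique point $a$ in $\varphi^\perp$. For $b,c\in\ell\cap\mathbb A$ we may therefore write
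$$\overrightarrow{bc}=a+\rho(b,c).$$
The function $\rho$ is defined on each line up to an additive constant, and $\rho(b,c)=-\infty$ only for $b=c$. A *similarity* between two lines is a bijection between their intersections with $\mathbb A$ that changes $\rho$ by a constant.

**Lemma 7.4.** *Any ordered pair of distinct elements of $\mathbb A$ is carried to any other by a similarity between the corresponding lines.*

*Proof.* Let $b,c,c'\in\mathbb A$ be noncollinear, and put $\ell=\ell(b,c)$ and $\ell'=\ell(b,c')$. We construct a similarity that fixes $b$ and sends $c$ to $c'$.

Choose a copoint $\chi$ killing $c$ and $c'$ but not $b$. It is finite at the points at infinity of $\ell$ and $\ell'$, since $\chi(\pi_cb)=\chi(\pi_{c'}b)=\chi(b)$. For $e\in\mathbb A$, the copoint $\chi_e=\chi\pi_e$ kills $e$ and agrees with $\chi$ on $\varphi^\perp$. So it kills exactly one element of $\ell\cap\mathbb A$ and one of $\ell'\cap\mathbb A$.

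For $e\in\ell\cap\mathbb A$, let $e'$ be the element of $\ell'\cap\mathbb A$ killed by $\chi_e$. By (4.1),
$$\chi_{e'}=\chi\pi_e\pi_{e'}=\chi_e\pi_{e'}=\chi_e.$$
By symmetry $e\mapsto e'$ is a bijection. It fixes $b$ and sends $c$ to $c'$.

Let $e,f\in\ell\cap\mathbb A$. We claim that $\chi_e(f')=\chi_e(f)$, and we may assume $f\ne f'$. The point $a=\pi_ff'$ is killed by $\varphi$ and $\chi$, hence by $\chi_e$. Moreover $f'\in\ell(a,f)$. Lemma 7.2 gives $k$ with $\chi_e(f')=\chi_e(f)+k$ and $\varphi(f')=\varphi(f)+k$, so $k=0$. Consequently
$$\chi(\overrightarrow{e'f'})=\chi_{e'}(f')=\chi_e(f)=\chi(\overrightarrow{ef}),$$
and the bijection is a similarity.

The set $\mathbb A$ is not contained in a line. Otherwise that line would be $V$, by Lemma 3.4(iii), and $\varphi^\perp$ would contain only one point modulo the shift. By (3.1), the pair would have rank one. So, passing through a point off the line when necessary, we can change either member of a pair by a similarity. Such changes connect all ordered pairs. ∎

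**Proposition 7.5.** *For all $b,c\in\mathbb A$, we have $b\vee c=b\vee\overrightarrow{bc}=c\vee\overrightarrow{bc}$.*

*Proof.* Some similarity exchanges any two distinct elements of $\mathbb A$, so $\rho$ is symmetric. We show that on each line it satisfies
$$\rho(b,c)\le\max(\rho(b,e),\rho(e,c)). \tag{7.1}$$

Suppose not. By Lemma 7.4, every pair of distinct elements can then be subdivided, on its line, into two pairs with strictly smaller $\rho$. Fix $b\ne c$, and a compact open subset $U$ of $\mathbb A$ containing $b$ but not $c$. Subdivide $(b,c)$ repeatedly, and at each stage take a step that leaves $U$. This gives $e_n\in U$ and $f_n\in\mathbb A\setminus U$ with $\pi_{e_n}f_n\to\mathbf 0$.

The integers $t_n=d(o,f_n)$ are at least $-\varphi(o)$. After extraction, $e_n\to e\in U$ and $f_n-t_n\to f\in P$. By Lemma 7.3, $\pi_ef=\mathbf 0$, so $f$ is a shift of $e$. Then $t_n=-\varphi(f_n-t_n)$ is eventually constant, and $f_n\to e$. This contradicts $f_n\notin U$, and proves (7.1).

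Now let $b\ne c$, let $a$ be the point at infinity of their line, and let $\chi$ be a copoint. If $\chi$ kills $a$, Lemma 7.2 applied to $\chi$ and $\varphi$ gives $\chi(b)=\chi(c)$. Otherwise $\chi$ kills some $e\in\mathbb A$ on the line. Then $\chi=\chi\pi_e$, and the values of $\chi$ at $b$, $c$ and $\overrightarrow{bc}$ are
$$\chi(a)+\rho(e,b),\qquad\chi(a)+\rho(e,c),\qquad\chi(a)+\rho(b,c).$$
In both cases, using (7.1) in the second, the largest of the three values occurs at least twice. Copoints separate vectors, so the three joins are equal. ∎

We use the following theorem of Hirai [21, Theorem 1.2 and Section 3.1]. Let $L$ be a modular lattice whose intervals have finite length. Suppose that the map sending $x$ to the join $x^+$ of its covers is an automorphism. Then the intervals $[x,x^+]$ have a common length $r$, and the chains $x_0<\dots<x_k<x_0^+$, taken modulo that automorphism, are the simplices of a Euclidean building of type $\widetilde A_{r-1}$.

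**Proposition 7.6.** *If $(L,\Gamma)$ has higher rank, then $L$ is modular, $r\ge3$, and $X(L)$ is the $1$-skeleton of a Euclidean building of type $\widetilde A_{r-1}$. Some interval $[x-1,x]$ is a projective geometry with at least three points on each line. If $\Gamma$ is transitive, the building is thick.*

*Proof.* We first show that, if $b$ is a point with $d(x,b)=1$, then $x\vee b$ covers $x$. Let $x<y\le x\vee b$. By the dual of Lemma 3.1(ii), there is a generic $\varphi$ with $\varphi(x)<\varphi(y)=0$. Then $\varphi(x)=-1$ and $\varphi(b)=0$. Choose a point $c\le y$ with $\varphi(c)=0$.

Every point $e\le x$ satisfies $\pi_be\le x$. This is clear if $e\in\varphi^\perp$. Otherwise Proposition 7.5 gives $\pi_be\le e\vee(b+\varphi(e))\le x$. Hence $\pi_bx\le x$, and
$$\overrightarrow{bc}\le\pi_b(x\vee b)=\pi_bx\le x.$$
By Proposition 7.5 again, $b\le c\vee\overrightarrow{bc}\le y$. Thus $y=x\vee b$, as required.

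Conversely, let $y$ cover $x$. Take a point below $y$ but not below $x$, and lower it to a point $b$ with $d(x,b)=1$. Then $y=x\vee b$. For any $x'\ge x$, the element $x'\vee y=x'\vee b$ therefore covers or equals $x'$. So $L$ is upper semimodular, and dually it is lower semimodular. Since its intervals are finite, it is modular [6, Chapter II].

The description of covers and Lemma 3.1(ii) show that the covers of $x$ have join $x+1$. So Hirai's theorem applies. The chain of subspaces $\{\mathbf 0\}\subsetneq\langle b\rangle\subsetneq\ell\subsetneq V$, for a line $\ell$ through $b$, gives $r\ge3$.

Write $o$ as a finite join of points. Choose a generic $\varphi$ opposite to all of them, and shift them to elements $b_1,\dots,b_m$ of $\mathbb A$. Put $x=\bigvee b_i\in L$. The elements $b_i\vee(x-1)$ are atoms of $[x-1,x]$ with join $x$, so this interval is complemented modular. If two of these atoms are distinct, Proposition 7.5 shows that $\overrightarrow{b_ib_j}\vee(x-1)$ is a third atom below their join. So they all lie in one direct factor, and the interval is directly indecomposable.

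It is therefore a projective geometry with at least three points on each line [6, Chapter IV]. In other words, the link of the vertex $x$ is thick. If $\Gamma$ is transitive, all links are thick. ∎

## 8. The structure theorem

It remains to assemble the preceding results.

**Proposition 8.1.** *Let $G$ be any Garside group. Its lattice is a finite direct product of Garside lattices $L_i$, permuted by $G$. After replacing the shift of each factor by a suitable root, each $L_i$ satisfies one of the following:*

*(i) $L_i\cong\mathbb Z$;*

*(ii) some element of $G$ preserving $L_i$ is strongly contracting in $X(L_i)$;*

*(iii) $L_i$ is modular, and $X(L_i)$ is the $1$-skeleton of a thick Euclidean building of type $\widetilde A_n$ with $n\ge2$.*

*Proof.* By Lemmas 1.3, 1.5 and 1.6, the factors give reduced pairs with transitive groups. If $L_i/\mathbb Z$ is finite, then $L_i\cong\mathbb Z$ by Section 3. Otherwise Proposition 6.1 or Proposition 7.6 applies. The shift acts trivially on $X(L_i)$, so the contracting element may be taken in $G$. ∎

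We use the following consequence of [5, Theorem H] and [23, Theorem 1.2]: a group acting properly on a geodesic space with a strongly contracting element is virtually cyclic or acylindrically hyperbolic.

*Proof of Theorem A.* There is a single factor. The generator $q$ of Lemma 1.6 commutes with left multiplications, so it is right multiplication by a root $\delta$ of $\Delta$. Central elements of $G$ define elements of $Q$, and a power of $\Delta$ is central. Hence $Z(G)$ has finite index in $\langle\delta\rangle$, and $G/Z(G)$ acts properly and vertex-transitively on $X$.

The three cases of Proposition 8.1 give the three cases of the theorem, with the projective geometry supplied by Proposition 7.6. In the second case, the last assertion of Proposition 6.1 shows that $G/Z(G)$ is not virtually cyclic, so it is acylindrically hyperbolic.

The graph $X$ is a single vertex in case (i), and is unbounded otherwise. In case (iii), any two vertices lie in a flat of dimension at least two, so there is no Morse element. A finitely generated acylindrically hyperbolic group has one [25]. Thus the cases are exclusive. ∎

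*Proof of Theorem B.* A decomposition of $G$ into Garside lattices would decompose $[1,\Delta]$, so $M$ is irreducible. In cases (i) and (iii) of Theorem A, the lattice $[1,\Delta]$ is modular. Hence case (ii) holds. ∎

*Proof of Theorem C.* The morphisms of the Garside groupoid starting at the base object form a Garside lattice. The group $G$ acts freely on it with finitely many orbits, and $z$ acts as a power of the shift. Let $\Gamma$ be generated by $G$ and the shift. Lemma 1.3 provides an admissible pair $(L,\Gamma)$.

Suppose this pair is reducible. Let $G'$ be the finite index subgroup of $G$ preserving all factors, let $F$ be a finite generating set of $G'$, and let $\sigma_i$ be the shift of the $i$-th factor. Since $\sigma_i$ commutes with $G'$, the elements $\sigma_i^no$ all lie in one set $L(F,k)$. By $(C_2)$, there are $z_i\in Z(G')$ and $n_i\ge1$ with $z_io=\sigma_i^{n_i}o$. Then $z_1$ and $z_2$ generate $\mathbb Z^2$, contrary to the hypothesis.

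So the pair is irreducible, and we may reduce it. The group $G/\langle z\rangle$ acts properly and cocompactly on $X(L)$. If $X(L)$ is finite, so is this group. Otherwise Propositions 6.1 and 7.6 conclude as before. ∎

**Example 8.2.** Join two atoms $a,b$ of a Garside monoid when the interval $[1,a\vee b]$ has more than four elements. Atoms in different direct factors are never joined. So Theorem B applies as soon as this graph is connected and some $a\vee b$, with $a\ne b$, fails to cover $a$.

For a spherical Artin monoid this graph is the Coxeter graph, and one recovers the acylindrical hyperbolicity theorem of [9] without using the classification of finite Coxeter groups. The test requires neither a Coxeter group nor a length-preserving presentation. For instance, it applies to the monoid $\langle a,b\;;\ aba=b^2\rangle^+$ of [13], where $1<a<ab<a\vee b$.
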